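# Szegő's extremum problem without Szegő's condition: a pointwise Weyl law for canonical systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary canonical system we determine the growth of the reproducing kernel at almost every point of the absolutely continuous spectrum. This gives the long-time behaviour of the Hamiltonians produced by the inverse spectral problem. It also removes the Szegő condition from the theorems of Máté–Nevai–Totik and Totik on Christoffel functions, and removes ergodicity from the theorem of Avila–Last–Simon. As an application, we prove strong ballistic transport on the absolutely continuous subspace of every bounded Jacobi matrix that has a density of states.

## 1. Introduction

### The problem

Let $H\ge0$ be a real, locally integrable $2\times2$ matrix function on $[0,\infty)$ with $\int\operatorname{tr}H=\infty$ and $h_{11}\not\equiv0$. Let $M$, with columns $X,Y$, solve
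$$\Omega\,\partial_tM=zHM,\qquad M(0,z)=I,\qquad \Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
The Weyl function $m$ is defined on $\mathbb C_+$ by $mX+Y\in L^2_H$. The spectral measure $d\mu=w\,dx+d\mu_s$ is defined by
$$m(z)=c+c'z+\int\Big(\frac1{x-z}-\frac x{1+x^2}\Big)d\mu(x).$$
Let $\Sigma$ be the set of $\xi\in\mathbb R$ at which $m(\xi):=m(\xi+i0)$ exists and lies in $\mathbb C_+$. It equals $\{w>0\}$ up to a Lebesgue null set, and on it we take $w=\operatorname{Im}m/\pi$. Put
$$K_t(z,\zeta)=\int_0^tX(r,\zeta)^*H(r)X(r,z)\,dr,\qquad T(t)=\int_0^t\sqrt{\det H}.$$
Let $N_t$ be the counting measure of the zeros of $X_1(t,\cdot)$, which are the eigenvalues of the system on $[0,t]$. Changing the boundary condition at $t$ changes the count in an interval by at most one.

Makarov and Poltoratski [MP] recover $H$ from $\mu$ through the identity $K_t(0,0)=\int_0^th_{11}$. (Their measure is $\pi\mu$ and their kernel is $K_t/\pi$.) The Hamiltonian of the translated Weyl function $m(\xi+\cdot)$ is
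$$H^\xi(t)=M(t,\xi)^{\mathsf T}H(t)M(t,\xi).$$
In several of their examples, $h_{11}(t)$ tends to the reciprocal of the density at the origin. For instance, for $\pi w=1+\cos x$ its successive values are $1,\frac13,\frac23,\frac25,\frac35,\ldots\to\frac12$.

To find the general law one must find the asymptotics of $K_t(\xi,\xi)$. For periodic measures this is Szegő's extremum problem on the unit circle.

### What was known

Let $d\sigma=W\frac{d\theta}{2\pi}+d\sigma_s$ be a probability measure on the circle with infinite support and orthonormal polynomials $\varphi_j$. Its Christoffel function is $\lambda_n=(\sum_{j<n}|\varphi_j|^2)^{-1}$.

* Szegő proved $n\lambda_n\to W$ for smooth positive weights. Máté, Nevai and Totik [MNT] proved it almost everywhere under the Szegő condition $\log W\in L^1$. Bessonov and Nicolau [BN] recently obtained a strong Cesàro form, again in the Szegő class.
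* The local versions, on the circle and on the line, require Stahl–Totik regularity and integrability of the logarithm of the weight on an interval [MNT, To, Fi]. For continuous analogues see [Gu, Ei].
* For a Jacobi matrix with density of states $\nu$, Avila, Last and Simon [ALS, (1.19)] state the hope that $K_n(\xi,\xi)/n\to\nu'(\xi)/w(\xi)$ a.e. on $\Sigma$. They prove it for almost every member of an ergodic family.
* Eichinger, Lukić and Simanek [ELS] proved sine-kernel universality on $\Sigma$ for all systems, at the scale $1/K_t(\xi,\xi)$. They leave the size of this scale as a separate question.
* Last and Simon [LS] showed that the Cesàro means of the squared norms of transfer matrices have finite *lower* limit a.e. on $\Sigma$.

Some averaging is necessary. Transfer matrices need not be bounded a.e. on $\Sigma$ [Av], and $\varphi_n^*$ can diverge everywhere for a Szegő measure [De].

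### New results

**Theorem 1 (pointwise Weyl law).** *For every canonical system there is a set $\Sigma^*\subset\Sigma$ with $|\Sigma\setminus\Sigma^*|=0$ such that the following holds for each $\xi\in\Sigma^*$.*

*(a) For every $\varepsilon>0$ there are $\delta,C,t_0>0$ such that*
$$\big|N_t(I)-w(\xi)K_t(\xi,\xi)|I|\big|\le\varepsilon K_t(\xi,\xi)|I|+C$$
*for all $t>t_0$ and all intervals $I\ni\xi$ with $|I|<\delta$.*

*(b) Suppose that $t_n,\tau_n\to\infty$ and that $N_{t_n}/\tau_n\to\nu$ vaguely in a neighbourhood of $\xi$. Then $\nu$ has a finite derivative at $\xi$, and*
$$\frac{K_{t_n}(\xi,\xi)}{\tau_n}\to\frac{\nu'(\xi)}{w(\xi)}.$$

Universality gives (a) for intervals of length $O(1/K_t(\xi,\xi))$. The point here is that $\delta$ does not depend on $t$, so the microscopic and macroscopic densities of eigenvalues agree.

For $\eta\in\mathbb C_+$, the constant Hamiltonian of determinant one with Weyl function $\eta$ is
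$$H_\eta=\frac1{\operatorname{Im}\eta}\begin{pmatrix}1&-\operatorname{Re}\eta\\-\operatorname{Re}\eta&|\eta|^2\end{pmatrix}.$$

**Theorem 2.** *Suppose that $T(t)\to\infty$ and $|\Sigma|>0$. The following are equivalent:*

1. *$\limsup_{t\to\infty}\log K_t(i,i)/(2T(t))\le1$.*
2. *$K_t(\xi,\xi)/T(t)\to1/(\pi w(\xi))$ for every $\xi\in\Sigma^*$.*
3. *The same limit holds for at least one $\xi\in\Sigma$.*

*If these hold and $\det H=1$, then*
$$\frac1t\int_0^t\|H^\xi(r)-H_{m(\xi)}\|\,dr\to0\qquad(\xi\in\Sigma^*).\tag{1}$$

In §5 we verify condition 1 for Dirac systems with potentials decaying in the mean, and for a large class of the Paley–Wiener systems of [MP].

Call $\sigma$ *regular* if $\varphi_n^*(0)^{1/n}\to1$. By the Erdős–Turán theorem, this holds whenever $W>0$ a.e.

**Theorem 3 (Szegő's extremum problem).** *Suppose that $\sigma$ is not singular. Then $n\lambda_n\to W$ almost everywhere on the circle if and only if $\sigma$ is regular. In that case*
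$$\frac1n\sum_{j<n}\big|W|\varphi_j|^2-1\big|\to0\quad\text{a.e. on }\{W>0\}.$$
*In particular, both conclusions hold whenever $W>0$ a.e.*

**Theorem 4.** *Let $\mu$ be any probability measure on $\mathbb R$ with compact infinite support. Let $p_j,q_j$ be its orthonormal and second-kind polynomials, let $K_n(x,y)=\sum_{j<n}p_j(x)p_j(y)$, and let $\nu_n$ be the normalized zero counting measure of $p_n$.*

*(a) For $\xi\in\Sigma^*$, both $K_n(\xi,\xi)$ and $\sum_{j<n}(p_j(\xi)^2+q_j(\xi)^2)$ are comparable to $n$.*

*(b) Suppose that $\nu_n\to\nu$, possibly along a subsequence. Then along it, for every $\xi\in\Sigma^*$,*
$$K_n(\xi,\xi)/n\to\nu'(\xi)/w(\xi),\qquad n\big(x^{(n)}_{j+1}-x^{(n)}_j\big)\to1/\nu'(\xi)\quad(j\in\mathbb Z).$$
*Here $x_j^{(n)}$ are the zeros of $p_n$, numbered from $\xi$.*

*(c) Let $f\in L^2(\mu)$ and let $P_jf$ be the partial sums of its expansion in the $p_j$. Then $\frac1n\sum_{j=1}^n|P_jf-f|\to0$ a.e. on $\{w>0\}$.*

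Part (a) replaces the lower limit of [LS] by a supremum. Part (b) proves [ALS, (1.19)] in full. For Stahl–Totik regular measures, $\nu$ is the equilibrium measure of the support [ST], so (b) is Totik's theorem with no Szegő condition.

**Theorem 5 (ballistic transport).** *Let $J$ be a bounded half-line Jacobi matrix with density of states $\nu=\lim\nu_n$, and let $Q$ be the position operator. Then $V=1/(\pi\nu'(J))$ is bounded and injective on $\mathcal H_{ac}(J)$. For $\psi\in\mathcal H_{ac}(J)$, as $\tau\to+\infty$,*
$$e^{i\tau J}\chi(Q/\tau)e^{-i\tau J}\psi\to\chi(V)\psi\qquad(\chi\in C_0(\mathbb R)),\tag{2}$$
$$\tau^{-1}e^{i\tau J}Qe^{-i\tau J}\psi\to V\psi\qquad\text{if also }\psi\in D(Q).\tag{3}$$
*On $\ell^2(\mathbb Z)$ the same limits hold, with a bounded injective self-adjoint $V$, provided that both half-lines have a density of states. If both equal $\nu$, then $|V|=1/(\pi\nu'(J))$.*

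This covers every almost periodic Jacobi matrix and almost every member of any bounded ergodic family. To my knowledge, (3) was previously known only in structured settings, such as periodic, limit-periodic, reducible quasi-periodic or scattering ones. The general lower bounds were time-averaged. See [DMY, GK].

**Method.** A sum rule expresses the difference between the microscopic and macroscopic densities through a positive measure $\kappa_t$. We must show that $\kappa_t$ does not concentrate at the base point. With no Szegő condition, transfer matrices may be exponentially large arbitrarily near $\xi$. We prove a Hölder bound for their logarithm in terms of the distance to a fixed compact set. Any positive Hölder exponent suffices, because the Marcinkiewicz integral of that set converges almost everywhere.

## 2. Results used

The first two facts are standard; see [Re].

**(F1) Bessel's inequality.** For $f\in L^2_H(0,t)$,
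$$\int\Big|\int_0^tf^{\mathsf T}HX(\cdot,x)\Big|^2d\mu(x)\le\int_0^tf^*Hf.$$
The same holds for $Y$ with the measure of $-1/m$, whose density on $\Sigma$ is $w/|m|^2$.

**(F2) The Krein–de Branges formula.**
$$\limsup_{y\to\infty}y^{-1}\log|X_1(t,iy)-iX_2(t,iy)|=T(t).$$

Fix $\xi\in\Sigma$, write $\eta=m(\xi)$, and set
$$R=\frac1{\sqrt{\operatorname{Im}\eta}}\begin{pmatrix}\operatorname{Im}\eta&\operatorname{Re}\eta\\0&1\end{pmatrix},\qquad U_t(z)=R^{-1}M(t,\xi)^{-1}M(t,\xi+z)R.$$
Then $\det R=1$ and $R^{\mathsf T}H_\eta R=I$. Also $U_t$ is the transfer matrix of $\widetilde H=R^{\mathsf T}H^\xi R$, and $\det\widetilde H=\det H$. Put
$$s_t=\tfrac12\int_0^t\operatorname{tr}\widetilde H.$$
Since the system is in the limit point case, $s_t\to\infty$. From now on $t$ is large.

**(F3) Microscopic universality** [ELS, Theorem 1.8, conjugated by $R$]. As $t\to\infty$,
$$\frac1{s_t}\int_0^t\widetilde H\to I,\qquad U_t(z/s_t)\to\begin{pmatrix}\cos z&-\sin z\\ \sin z&\cos z\end{pmatrix}$$
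locally uniformly in $z$. In particular,
$$s_t\sim\pi w(\xi)K_t(\xi,\xi).\tag{4}$$

## 3. A sum rule

Let $e=(1,i)^{\mathsf T}/\sqrt2$. Define entire functions
$$a=a_t=e^*U_te,\qquad E=U_{11}-iU_{21},\qquad E^\#=U_{11}+iU_{21},\qquad b=E-a.$$
Gronwall's inequality, the differential equation and (F3) give
$$|a(z)|\le \exp(2s_t|z|),\quad a(0)=1,\quad a'(0)=-is_t,\quad a_t(z/s_t)\to \exp(-iz).\tag{5}$$

Let $\mathcal J=-i\Omega$. For $\operatorname{Im}z\ge0$, the matrix $Z(r)=U_tU_r^{-1}$ satisfies
$$\partial_r(Z\mathcal JZ^*)=-2\operatorname{Im}z\;Z\Omega^{\mathsf T}\widetilde H\Omega Z^*\le0.$$
Hence $U_t\mathcal JU_t^*\ge\mathcal J$. Evaluating this form at $e$ gives
$$|a|^2-|b|^2\ge1\qquad(\operatorname{Im}z\ge0).\tag{6}$$

So $\Theta_t=i\log a_t$, with $\Theta_t(0)=0$, is analytic on the closed upper half-plane, and $\operatorname{Im}\Theta_t=\log|a_t|\ge0$ there. On the real line, $\log|a_t(x)|=O(x^2)$ near $0$. Define the positive measure
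$$d\kappa_t(x)=\frac{\log|a_t(x)|}{\pi s_tx^2}\,dx.$$

**Lemma 6.** *We have*
$$\frac{T(t)}{s_t}+\kappa_t(\mathbb R)=1,\tag{7}$$
$$\frac{\Theta_t(z)}{s_t}=z+z^2\int\frac{d\kappa_t(x)}{x-z}\qquad(z\in\mathbb C_+),\tag{8}$$
$$\tfrac12\log K_t(i,i)-T(t)=s_t\int\frac{x^2\,d\kappa_t(x)}{1+(x+\xi)^2}+O(\log s_t).\tag{9}$$

*Proof.* The Herglotz representation of $\Theta_t$, with $\Theta_t(0)=0$, shows that $\kappa_t$ is finite and that
$$\Theta_t(z)=\beta z+s_tz\int\frac x{x-z}\,d\kappa_t(x),\qquad\beta=\lim_{y\to\infty}\frac{\log|a(iy)|}y.\tag{10}$$
By (6), $E/a=1+b/a$ has positive real part. Therefore $\log|E/a|(iy)=O(\log y)$, and (F2) applied to $\widetilde H$ gives $\beta=T(t)$. Divide (10) by $z=iy$ and let $y\to0$. Since $\Theta_t'(0)=s_t$, we get (7). Substituting (7) into (10) gives (8).

For (9), take $z=i-\xi$. The Lagrange identity reads
$$4\operatorname{Im}\eta\,K_t(i,i)=|E(z)|^2-|E^\#(z)|^2=|a|^2\,|1+b/a|^2\,\big(1-|E^\#/E|^2\big).$$
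Both $b/a$ and $E^\#/E$ map $\mathbb C_+$ into the unit disc. By (F3), their values at $i/s_t$ tend to $0$ and $\exp(-2)$. The Schwarz–Pick lemma then bounds their moduli at the fixed point $z$ by $1-c/s_t$. Hence
$$\tfrac12\log K_t(i,i)=\log|a(z)|+O(\log s_t).$$
Now take imaginary parts in (10). ∎

## 4. The main estimate

We use a standard growth lemma.

**Lemma 7.** *There is an absolute constant $\alpha\in(0,1)$ with the following property. Let $u\ge0$ be continuous and subharmonic on $\mathbb C$, and let $g\in\mathbb R$. If $u$ vanishes on a subset of $(g-r,g+r)$ of measure at least $r$, then*
$$\max_{|z-g|\le r/2}u\le2^{-\alpha}\max_{|z-g|\le r}u.$$

*Proof.* Normalize so that $g=0$, $r=1$ and $u\le1$ on the unit disc $\mathbb D$. Then $u$ vanishes on a subset of $[-\frac34,\frac34]$ of measure at least $\frac12$.

Let $\Delta=\{|z-i/2|\le\frac14\}$. The Poisson kernel of the upper half-disc is bounded below on $\Delta\times[-\frac34,\frac34]$. Thus $u\le1-c$ on $\Delta$ for an absolute $c>0$.

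In $\mathbb D\setminus\Delta$ we get $u\le1-c\,\omega$, where $\omega$ is the harmonic measure of $\partial\Delta$. This $\omega$ is bounded below on $\{|z|\le\frac12\}\setminus\Delta$. ∎

**Definition of $\Sigma^*$.** For $k\in\mathbb N$ put
$$S_k=\{x\in\Sigma:\ w(x)\min(1,|m(x)|^{-2})>1/k\},$$
$$G_k=\{g\in[-k,k]:\ |S_k\cap(g-r,g+r)|\ge\tfrac32r\ \text{ for all }0<r\le1/k\}.$$
The sets $S_k$ increase to $\Sigma$. The sets $G_k$ are compact, and by Lebesgue's density theorem they cover almost all of $\Sigma$. For nonempty $G_k$ consider the Marcinkiewicz integral
$$\mathcal M_k(\xi)=\int_{|x-\xi|<1}\frac{\operatorname{dist}(x,G_k)^\alpha}{|x-\xi|^{1+\alpha}}\,dx.$$
For $x\notin G_k$ we have $\int_{G_k}|x-\xi|^{-1-\alpha}d\xi\le\frac2\alpha\operatorname{dist}(x,G_k)^{-\alpha}$. Hence $\int_{G_k}\mathcal M_k<\infty$ by Fubini's theorem. The set
$$\Sigma^*=\{\xi\in\Sigma:\ \xi\in G_k\text{ and }\mathcal M_k(\xi)<\infty\text{ for some }k\}$$
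therefore has full measure in $\Sigma$.

**Proposition 8.** *If $\xi\in\Sigma^*$, then*
$$\lim_{\delta\to0}\ \limsup_{t\to\infty}\ \kappa_t([-\delta,\delta])=0.$$

*Proof.* Choose $k$ as in the definition of $\Sigma^*$. Write $S=S_k-\xi$, $G=G_k-\xi$, $d(x)=\operatorname{dist}(x,G)$ and $s=s_t$. Note that $0\in G$. Constants may depend on $\xi$ and $k$, but not on $t$.

*Step 1: an $L^2$ bound on $S$.* The differential equation gives
$$M(t,\xi)^{-1}M(t,\xi+x)-I=x\,\Omega^{-1}\int_0^tM(r,\xi)^{\mathsf T}H(r)M(r,\xi+x)\,dr.$$
Apply (F1) to each of the four entries of the integral. Both densities in (F1) exceed $1/k$ on $S_k$. Also $\int_0^t\operatorname{tr}H^\xi=O(s)$ and $|a-1|\le\|U_t-I\|$. Hence
$$\int_S\frac{|a(x)-1|^2}{x^2}\,dx\le C_0s.\tag{11}$$

*Step 2: a pointwise bound.* Fix $x$ with $1/s\le\rho:=|x|\le1/(2k)$. Let $g\in G$ be nearest to $x$. Then $|x-g|=d(x)\le\rho$, so the disc $|z-g|\le2\rho$ lies in the disc $|z|\le4\rho$.

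Put $C_1=\sqrt{32C_0}$ and $\Lambda=1+C_1s\rho$. By (11) and Chebyshev's inequality,
$$\big|\{y\in S:\ |y|\le4\rho,\ |a(y)|>\Lambda\}\big|\le\frac{16\rho^2C_0s}{(C_1s\rho)^2}=\frac1{2s}.$$
Consider the subharmonic function $u=\log^+(|a|/\Lambda)$. For every $r\in[1/s,2\rho]$, it vanishes on a subset of $(g-r,g+r)$ of measure at least $\frac32r-\frac1{2s}\ge r$. By (5), $u\le8s\rho$ on the disc $|z-g|\le2\rho$.

Let $r_*=\max(d(x),1/s)\le\rho$, and choose $j\ge1$ with $2^{-j}\rho<r_*\le2^{1-j}\rho$. Applying Lemma 7 $j$ times, starting from radius $2\rho$, gives
$$u(x)\le8s\rho\,2^{-j\alpha}\le8s\rho\,(r_*/\rho)^\alpha.$$
Consequently
$$\frac{\log|a(x)|}{sx^2}\le\frac{8\,d(x)^\alpha}{|x|^{1+\alpha}}+\frac8{s^\alpha|x|^{1+\alpha}}+\frac{\log(1+C_1s|x|)}{sx^2}.$$
For $L\ge1$ and $\delta\le1/(2k)$, integration yields
$$\pi\kappa_t\{L/s\le|x|\le\delta\}\le8\int_{-\delta}^\delta\frac{d(x)^\alpha\,dx}{|x|^{1+\alpha}}+2\int_L^\infty\Big(\frac8{v^{1+\alpha}}+\frac{\log(1+C_1v)}{v^2}\Big)dv.\tag{12}$$
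The right side does not depend on $t$. Since $\mathcal M_k(\xi)<\infty$, it tends to $0$ as $\delta\to0$ and $L\to\infty$.

*Step 3: the microscopic range.* The entire function $f_t(z)=a(z/s)\overline{a(\bar z/s)}-1$ vanishes to second order at $0$. By (5) it tends to $0$ locally uniformly, and by the maximum principle so does $f_t(z)/z^2$. For fixed $L$,
$$\kappa_t([-L/s,L/s])\le\frac1{2\pi}\int_{-L}^L\frac{f_t(v)}{v^2}\,dv\to0.$$
Together with (12), this proves the proposition. ∎

## 5. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Let $n_t$ be the right-continuous distribution function of $N_t(\xi+\cdot)$ with $n_t(0)=0$. We claim that
$$|\operatorname{Re}\Theta_t(x)-\pi n_t(x)|\le3\pi\qquad(x\in\mathbb R).\tag{13}$$
By (6), $\operatorname{Re}\Theta_t=-\arg a$ differs by less than $\pi/2$ from $-\arg E$. The latter is the continuous polar angle of the first column of $U_t(x)$. The vector $X(t,\xi+x)$ is the image of this column under a fixed real matrix of positive determinant, and such a matrix changes increments of the angle by less than $\pi$. Finally, the angle of $X(t,y)$ has $y$-derivative $K_t(y,y)/|X(t,y)|^2>0$, and it equals $\pi/2$ modulo $\pi$ exactly at the eigenvalues. This proves (13).

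Take any sequences with $r_n\downarrow0$ and $s_{t_n}r_n\to\infty$. Let $\tilde\kappa_n$ be the image of $\kappa_{t_n}$ under $x\mapsto x/r_n$. By (8),
$$\frac{\Theta_{t_n}(r_nz)}{s_{t_n}r_n}-z=z^2\int\frac{d\tilde\kappa_n(v)}{v-z}.\tag{14}$$
The measures $\tilde\kappa_n$ have mass at most $1$ by (7). By Proposition 8, their mass on each compact set tends to $0$.

For $\phi\in C_c^\infty(\mathbb R)$, the functions
$$v\mapsto\int\phi(x)\frac{(x+iy)^2}{v-x-iy}\,dx$$
converge uniformly, as $y\downarrow0$, to a function in $C_0(\mathbb R)$. So the restriction to $\mathbb R$ of the left side of (14) tends to $0$ as a distribution. By (13),
$$\frac{\pi n_{t_n}(r_nx)}{s_{t_n}r_n}\to x$$
as distributions. The functions on the left are nondecreasing, so the convergence is locally uniform.

Write $K=K_t(\xi,\xi)$. In view of (4), we have proved that
$$\frac{N_t(I)}{K|I|}\to w(\xi)\qquad\text{whenever }\xi\in I,\quad|I|\to0,\quad K|I|\to\infty.$$
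Hence there are $\delta$ and $L$ such that (a) holds with $C=0$ for $L/K\le|I|<\delta$. For large $t$, any shorter interval lies in one of length $L/K<\delta$. For such an interval both $N_t(I)$ and $K|I|$ are bounded. This proves (a).

For (b), take $\varepsilon<w(\xi)$. Fix a sufficiently short interval $I\ni\xi$ whose endpoints are not atoms of $\nu$. Dividing (a) by $\tau_n|I|$ gives
$$(w(\xi)-\varepsilon)\limsup_n\frac{K_{t_n}(\xi,\xi)}{\tau_n}\le\frac{\nu(I)}{|I|}\le(w(\xi)+\varepsilon)\liminf_n\frac{K_{t_n}(\xi,\xi)}{\tau_n}.$$
Since $\varepsilon$ is arbitrary, (b) follows. ∎

### Proof of Theorem 2

Assume condition 1 and let $\xi\in\Sigma^*$. Since $T(t)\le s_t$, the nonnegative integral in (9) tends to $0$. Its integrand is bounded below on $\{|x|\ge\delta\}$, so $\kappa_t\{|x|\ge\delta\}\to0$ for every $\delta>0$. Proposition 8 now gives $\kappa_t(\mathbb R)\to0$. By (7) and (4), this is condition 2.

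Condition 2 implies condition 3 because $\Sigma^*$ is nonempty.

Under condition 3, (4) and (7) give $s_t\sim T(t)$ and $\kappa_t(\mathbb R)\to0$. The integrand in (9) is bounded, so condition 1 follows.

Now let $\det H=1$. The eigenvalues of $\widetilde H$ are $\lambda\ge1$ and $1/\lambda$, and
$$\|\widetilde H-I\|^2=(\lambda-1)^2=\lambda(\operatorname{tr}\widetilde H-2)\le\operatorname{tr}\widetilde H\,(\operatorname{tr}\widetilde H-2).$$
By the Cauchy–Schwarz inequality and $s_t\sim t$,
$$\frac1t\int_0^t\|\widetilde H-I\|\le\Big(\frac{2s_t}t\Big)^{1/2}\Big(\frac{2s_t}t-2\Big)^{1/2}\to0.$$
This is (1). ∎

### Three classes of examples

**Paley–Wiener systems.** Let $\mu$ be sampling for all Paley–Wiener spaces $PW_t$, and let $\det H=1$. Suppose that $w>0$ a.e. Suppose also that for some $c,\ell>0$, the set $\{w>c\}$ meets every interval of length $\ell$ in measure at least $c$. Then (1) holds for almost every real $\xi$.

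To see this, recall from [MP, §3.4] that $K_t(i,i)$ is the supremum of $|F(i)|^2$ over $F\in PW_t$ with $\|F\|_{L^2(\mu)}\le1$. The Logvinenko–Sereda inequality holds with a constant exponential in $t$ [Ko], so $\|F\|_{L^\infty(\mathbb R)}\le\exp(C(t+1))$. Using $\log^+|F|\le|F|^2$ on $\{w>\varepsilon\}$, we obtain
$$\log|F(i)|\le t+\frac1\pi\int\frac{\log^+|F|}{1+x^2}\,dx\le t+\frac1\varepsilon+C(t+1)\int_{\{w\le\varepsilon\}}\frac{dx}{1+x^2}.$$
Letting $t\to\infty$ and then $\varepsilon\to0$ gives condition 1.

**Dirac systems.** A system $\Omega X'=(zH_0+\mathcal V)X$, with $\mathcal V$ real symmetric, becomes canonical after left multiplication by the inverse of its transfer matrix at $z=0$. This preserves $m$, $K_t$, $H^\xi$ and $T$. Suppose that $H_0=I$ and $\int_0^t\|\mathcal V\|=o(t)$. Gronwall's inequality gives $|X(t,i)|\le\exp(t+o(t))$, so (1) holds a.e. on $\Sigma$. This includes every $\mathcal V\in L^p$ with $1\le p<\infty$.

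**Schrödinger operators.** For a locally integrable potential bounded below, Sturm comparison gives $N_t(I)=O(t)$ on bounded intervals. By Theorem 1(a) and (F3), every solution $u$ at an energy in $\Sigma^*$ satisfies $\int_0^t|u|^2=O(t)$.

## 6. Orthogonal polynomials

### Proof of Theorem 3

We use the correspondence of [MP, §6] in explicit form. Let $\alpha_n$ be the Verblunsky coefficients of $\sigma$, $\psi_n$ its second-kind polynomials, and $F$ its Carathéodory function. We use these standard facts in the unit disc [Si]:
$$|\varphi_n|\le|\varphi_n^*|,\qquad|\varphi_n^*(\zeta)|^2\ge1-|\zeta|^2,\qquad\psi_n^*/\varphi_n^*\to F.\tag{15}$$
Put
$$\Gamma=\begin{pmatrix}1&i\\1&-i\end{pmatrix},\qquad B_n=\frac1{\sqrt{1-|\alpha_n|^2}}\,\Gamma^{-1}\begin{pmatrix}1&-\bar\alpha_n\\-\alpha_n&1\end{pmatrix}\Gamma\in SL(2,\mathbb R).$$
Let $\Pi_0=I$ and $\Pi_n=B_{n-1}\cdots B_0$. Define $H=\Pi_n^{\mathsf T}\Pi_n$ on $[\frac n2,\frac{n+1}2)$, so that $\det H=1$. On this interval $\Pi_nX$ solves the free system. The Szegő recursion therefore gives
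$$\Gamma\Pi_nX(t,z)=e^{-inz/2}\begin{pmatrix}e^{i(t-n/2)z}\varphi_n(e^{iz})\\ e^{-i(t-n/2)z}\varphi_n^*(e^{iz})\end{pmatrix}.$$
The same formula holds for $Y$, with $(i\psi_n,-i\psi_n^*)$ in place of $(\varphi_n,\varphi_n^*)$.

Since $mX+Y\in L^2_H$, we have $m(z)\varphi_n^*(e^{iz})-i\psi_n^*(e^{iz})\to0$. By (15), $m(z)=iF(e^{iz})$, and so $\pi w=W$. Moreover, for real $\theta$ and $t\in[\frac n2,\frac{n+1}2)$,
$$h^\theta_{11}(t)=|\varphi_n(e^{i\theta})|^2,\qquad K_{n/2}(\theta,\theta)=\frac1{2\lambda_n(e^{i\theta})}.$$
At $z=i$, using (15),
$$K_{n/2}(i,i)\asymp\sum_{j<n}e^j|\varphi_j^*(1/e)|^2.$$
Thus condition 1 of Theorem 2 is equivalent to $\log|\varphi_n^*(1/e)|=o(n)$. By (15), the functions $\log|2\varphi_n^*|$ are positive and harmonic in $|\zeta|<\frac12$. Harnack's inequality shows that the condition is equivalent to $\log\varphi_n^*(0)=o(n)$, which is regularity.

Theorem 2 now gives all the assertions on $\{W>0\}$, including the necessity of regularity. The strong Cesàro limit is the upper left entry of (1).

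It remains to treat $\{W=0\}$. The number $\lambda_n(e^{i\theta})$ is the minimum of $\int|p|^2d\sigma$ over polynomials of degree less than $n$ with $p(e^{i\theta})=1$. Testing with $\frac1n\sum_{j<n}(\zeta e^{-i\theta})^j$ bounds $n\lambda_n$ by the Fejér mean of $\sigma$. That mean tends to $W$ a.e. ∎

### Proof of Theorem 4

Use the standard embedding of Jacobi matrices [Re, ELS]: set $H=v_nv_n^{\mathsf T}$ on $[n,n+1)$, where $v_n=(p_n(0),q_n(0))^{\mathsf T}$. On this interval $v_n^{\mathsf T}M(t,z)=(p_n(z),q_n(z))$. The spectral measure is $\mu$, and the two meanings of $K_n$ agree. Also $|N_n(I)-n\nu_n(I)|\le1$ for every interval $I$. Let $c_j$ denote the off-diagonal Jacobi parameters, which are bounded.

(a) Theorem 1(a) and $N_n(I)\le n+1$ give $K_n(\xi,\xi)=O(n)$. By (F3), $\sum_{j<n}(p_j^2+q_j^2)(\xi)\asymp K_n(\xi,\xi)$. The Wronskian identity $c_j(p_{j-1}q_j-p_jq_{j-1})=1$ bounds this sum below by a positive multiple of $n$.

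(b) The first limit is Theorem 1(b), and $\nu'(\xi)>0$ by (a). By [ELS, Theorem 1.2] and the Freud–Levin theorem quoted there,
$$w(\xi)K_n(\xi,\xi)\big(x_{j+1}^{(n)}-x_j^{(n)}\big)\to1.$$
This gives the second limit.

(c) Given (a), this is Freud's classical argument [Fr]. Almost every $x\in\Sigma^*$ satisfies
$$\int_{|y-x|<r}|f(y)-f(x)|^2d\mu(y)=o(r).\tag{16}$$
Split $f-f(x)=f_1+f_2$, where $f_1$ is the restriction to $|y-x|<1/n$. For $j\le n$,
$$|P_jf_1(x)|^2\le K_n(x,x)\|f_1\|^2=o(1).$$
Let $h(y)=f_2(y)/(x-y)$, with expansion coefficients $h_j$. Summing (16) over dyadic annuli gives $\|h\|^2=o(n)$. By the Christoffel–Darboux formula,
$$P_jf_2(x)=c_j\big(p_j(x)h_{j-1}-p_{j-1}(x)h_j\big).$$
Therefore $\sum_{j=1}^n|P_jf_2(x)|\le CK_{n+1}(x,x)^{1/2}\|h\|=o(n)$. ∎

## 7. Proof of Theorem 5

Identify the half-line space with $L^2(\mu)$. Then $\mathcal H_{ac}=L^2(\Sigma^*,w\,dx)$. By Theorem 4, $V(x)=1/(\pi\nu'(x))$ is positive and finite on $\Sigma^*$.

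*Step 1: time averages.* Let $\psi$ be bounded and vanish outside
$$\{x\in\Sigma^*:\ w(x)\le C,\ \sup_nK_n(x,x)/n\le C\}$$
for some $C$. By Theorem 4(a), such functions form a dense subspace of $\mathcal H_{ac}$. Put $f=\psi w$.

Let $g$ be a Schwartz function whose transform $\hat g(h)=\int g(\tau)e^{-i\tau h}d\tau$ has compact support. For $v>0$, $L\ge1$ and $n=\lceil vL\rceil$,
$$\int g(\tau)\|1_{\{Q<vL\}}e^{-iL\tau J}\psi\|^2d\tau=\iint\frac{K_n(x,x+h/L)}L\,\hat g(h)\,\overline{f(x)}\,f(x+h/L)\,dx\,dh.\tag{17}$$
The sine-kernel limit [ELS, Theorem 1.2] states that
$$\frac{K_n\big(x,\,x+z/(w(x)K_n(x,x))\big)}{K_n(x,x)}\to\frac{\sin\pi z}{\pi z}$$
locally uniformly in $z$. With Theorem 4(b), it gives
$$\frac{K_n(x,x+h/L)}L\to\frac{\sin(\pi v\nu'(x)h)}{\pi w(x)h}\qquad(L\to\infty).$$
Where the integrand in (17) is nonzero, Cauchy–Schwarz bounds this kernel by $C(v+1)$. Also $f(\cdot+h/L)\to f$ in $L^2(\mathbb R)$. By dominated convergence and Fourier inversion, (17) tends to
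$$\int g(\tau)\int1_{\{|\tau|V(x)<v\}}|\psi(x)|^2\,d\mu(x)\,d\tau.$$

For $\chi\in C_c^1(\mathbb R)$, integrate this limit against $-\chi'(v)\,dv$ over $v>0$. The admissible $g$ are dense in $L^1$, so
$$\Phi_L(\tau):=\big\langle\chi(Q/L)e^{-iL\tau J}\psi,\,e^{-iL\tau J}\psi\big\rangle\to\int\chi(|\tau|V)|\psi|^2d\mu$$
in the weak-\* topology of $L^\infty(d\tau)$.

*Step 2: removing the average.* We have
$$|\Phi_L'|\le L\,\|[J,\chi(Q/L)]\|\,\|\psi\|^2\le2\|J\|\,\|\chi'\|_\infty\|\psi\|^2.$$
By the Arzelà–Ascoli theorem, the convergence is therefore pointwise. Take $\tau=1$ and write $\chi_L=e^{iLJ}\chi(Q/L)e^{-iLJ}$. Polarization and density give
$$\langle\chi_L\psi,\phi\rangle\to\langle\chi(V)\psi,\phi\rangle\qquad(\psi,\phi\in\mathcal H_{ac}).$$
Applying this to $|\chi|^2$ gives $\|\chi_L\psi\|\to\|\chi(V)\psi\|$. Hence $\chi_L\psi\to\chi(V)\psi$ in norm. Uniform approximation of $\chi$ proves (2) on the half-line.

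*Step 3: the whole line.* Setting one off-diagonal parameter to zero gives a rank-two perturbation $J_0=J_-\oplus J_+$. By the Kato–Rosenblum theorem, $\mathcal W=\operatorname{s-lim}e^{i\tau J_0}e^{-i\tau J}$ maps $\mathcal H_{ac}(J)$ unitarily onto $\mathcal H_{ac}(J_0)$. It intertwines $J$ and $J_0$, and its inverse is $\operatorname{s-lim}e^{i\tau J}e^{-i\tau J_0}$.

So (2) holds with $V=\mathcal W^{-1}(-V_-\oplus V_+)\mathcal W$, where $V_\pm$ are the half-line velocities. Injectivity and the formula for $|V|$ follow.

*Step 4: the position operator.* The operator $A=i[J,Q]$ is bounded. On $D(Q)$,
$$\tau^{-1}e^{i\tau J}Qe^{-i\tau J}=A_\tau+Q/\tau,\qquad A_\tau=\frac1\tau\int_0^\tau e^{irJ}Ae^{-irJ}dr.\tag{18}$$
Since $J$ is tridiagonal,
$$|\langle e^{-i\tau J}\delta_l,\delta_n\rangle|\le\sum_{k\ge|n-l|}\frac{(\tau\|J\|)^k}{k!}.$$
Put $v_0=4\|J\|$. This estimate shows that $\|1_{\{|Q|>v_0\tau\}}Qe^{-i\tau J}\phi\|\to0$ for finitely supported $\phi$.

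Let $\chi\in C_c(\mathbb R)$ satisfy $\chi(q)=q$ for $|q|\le v_0$. Then $(\chi_\tau-A_\tau)\phi\to0$ for finitely supported $\phi$, and by uniform boundedness for all $\phi$. By (2), $A_\tau\psi\to\chi(V)\psi$ for $\psi\in\mathcal H_{ac}$.

The limit cannot depend on the choice of $\chi$. Hence $\|V\|\le v_0$ and $A_\tau\psi\to V\psi$. Now (18) gives (3). ∎
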